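# Deterministic Connectivity with a Linear Number of Cut Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that finds the connected components of an $n$-vertex graph with $O(n)$ cut queries. It allows arbitrary nonnegative real weights, and it extends to hypergraphs. The bound is optimal. The best previous deterministic bounds were $O(n\log n/\log\log n)$ for simple graphs and $O(n\log n)$ for weighted graphs. We also find a spanning forest deterministically, with an optimal $O(n)$ queries in simple graphs and $O(n\log\log n)$ queries in weighted graphs. Along the way we obtain deterministic polynomial-time algorithms with optimal query complexity for coin weighing and graph reconstruction with positive real weights.

## 1. Introduction

A graph $G$ has a known set $V$ of $n$ vertices and unknown weights $w_{uv}\ge 0$. Its edges are the pairs of positive weight. It is *simple* if all weights are 0 or 1. A *cut query* on $S\subseteq V$ returns $\operatorname{cut}(S)$, the total weight of the edges between $S$ and $V\setminus S$. How many cut queries does a deterministic algorithm need to decide whether $G$ is connected?

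### Previous results

**Deterministic connectivity.** Harvey [Har08] finds a spanning forest with $O(n\log n)$ queries. The $\Omega(n\log n)$ communication lower bound of Hajnal, Maass and Turán [HMT88] implies that $\Omega(n)$ queries are necessary, even to decide connectivity of a simple graph. Apers et al. record this gap in [AEG+22, Table 1]. Liao and Chakrabarty [LC24] improved the upper bound for simple graphs to $O(n\log n/\log\log n)$ and left the true complexity open. For weighted graphs the best bound has remained $O(n\log n)$, which is also the bound used in the recent work [Lee26].

**Randomized connectivity.** Zero-error algorithms with $O(n)$ expected queries are known for spanning forests of simple graphs [AEG+22] and weighted graphs [LC24], and for the components of hypergraphs [CL26]. These are optimal among zero-error algorithms [AL21, ND26].

**Coin weighing and reconstruction.** A *sum query* to a vector $x\in\mathbb R^n_{\ge0}$ returns $x(S)=\sum_{j\in S}x_j$. An *additive query* to a graph returns $\operatorname{add}(S)$, the total weight of the edges inside $S$. Recovering a vector with $m$ nonzero entries, or a weighted graph with $m$ edges, takes $\Theta(m\log n/\log m)$ such queries.

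This upper bound was known nonconstructively [BM11] and by a randomized polynomial-time algorithm [Cho13]. The best deterministic polynomial-time bound was $O(m\log n/\log m+m\log\log m)$, due to Bshouty and Mazzawi [BM12]. Kim [Kim12, §5] asked for a deterministic polynomial-time coin-weighing algorithm without the second term.

### New results

All algorithms below are deterministic and run in polynomial time. For real weights we count arithmetic operations and comparisons on oracle answers. For rational weights the bit complexity is polynomial as well.

**Theorem 1.** *The connected components of a graph with nonnegative real weights can be found with $O(n)$ cut queries. Hence the deterministic cut-query complexity of connectivity is $\Theta(n)$, for both simple and weighted graphs.*

**Theorem 2.** *A spanning forest (a spanning tree of every component) can be found with $O(n)$ cut queries in a simple graph, and with $O(n\log\log n)$ cut queries in a graph with nonnegative real weights.*

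**Theorem 3.** *The connected components of a hypergraph with nonnegative real weights and hyperedges of any size can be found with $O(n)$ cut queries.*

**Theorem 4.** *A vector in $\mathbb R^n_{\ge0}$ with $m\ge2$ nonzero entries can be recovered with $O(m\log n/\log m)$ sum queries. A graph with $m\ge 2$ edges of positive real weight can be recovered with $O(m\log n/\log m)$ additive queries. Neither algorithm needs to know $m$.*

| Problem (deterministic, polynomial time) | Previous best | This paper |
|---|---|---|
| Components and spanning forest, simple graphs | $O(n\log n/\log\log n)$ [LC24] | $\Theta(n)$ |
| Components, weighted graphs and hypergraphs | $O(n\log n)$ [Har08, CL26] | $\Theta(n)$ |
| Spanning forest, weighted graphs | $O(n\log n)$ [Har08] | $O(n\log\log n)$ |
| Coin weighing and graph reconstruction, positive weights | $O\big(\frac{m\log n}{\log m}+m\log\log m\big)$ [BM12] | $\Theta\big(\frac{m\log n}{\log m}\big)$ |

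### Approach

We build on the idea that Chakrabarty and Liao [CL24] used to learn a partition with $O(n)$ rank queries. On sets already known to be independent, the oracle behaves like a sum oracle. Coin weighing then costs $O(1)$ queries per discovery, plus a small overhead, and each discovery is charged to a merge.

In a graph, this idea lets us solve many small subproblems together at $O(1)$ queries per vertex, provided that no edge joins two of them. The difficulty is that a general graph need not split into such subproblems.

We handle this with a breadth-first search in which every layer is padded to have at least $b\approx n^{1/7}$ vertices. Small layers that are far apart are independent, so they can be solved together. A large layer meets at most $b$ components of the graph explored so far, so coin weighing classifies its vertices directly.

To do this in polynomial time with real weights, we need a new coin-weighing algorithm. It rests on an identity that simulates integer coefficients using lines in a finite plane (Lemma 5).

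**Notation.** For disjoint $X,Y\subseteq V$, the total weight between them is
$$w(X,Y)=\tfrac12\big(\operatorname{cut}(X)+\operatorname{cut}(Y)-\operatorname{cut}(X\cup Y)\big).$$
It costs three cut queries, and it is positive exactly when an edge joins $X$ and $Y$.

## 2. Coin weighing with real weights

**Lemma 5.** *Let $B_1,\dots,B_t$ be disjoint sets of coordinates of a real vector $x$, and let $K\ge1$ be an integer. Give each coordinate $j$ of these sets a known coefficient $a_j\in\{0,\dots,K\}$. Then all $t$ numbers*
$$\mu_i=\sum_{j\in B_i}a_jx_j$$
*can be computed with $O(t+K^2)$ sum queries.*

*Proof.* Let $q=\max(K,\lceil\sqrt t\,\rceil)$ and choose a prime $p$ with $q\le p\le 2q$. Assign distinct points $P_1,\dots,P_t\in\mathbb F_p^2$ to the sets. For every slope $\sigma\in\{0,\dots,K-1\}$ and each of the $p$ lines $\ell$ of that slope, query
$$Q_\ell=\bigcup_{i:\,P_i\in\ell}\{j\in B_i: a_j>\sigma\}.$$
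Let $\mathcal L_i$ consist of the $K$ lines of these slopes that pass through $P_i$. For every $i$, also query
$$U_i=\Big(\bigcup_{\ell\in\mathcal L_i}Q_\ell\Big)\setminus B_i .$$

A coordinate $j\in B_i$ belongs to exactly $a_j$ of the sets $Q_\ell$ with $\ell\in\mathcal L_i$. A coordinate outside $B_i$ belongs to at most one of them, because two distinct lines through $P_i$ have no other common point. Therefore
$$\mu_i=\sum_{\ell\in\mathcal L_i}x(Q_\ell)-x(U_i).$$
The number of queries is $t+Kp=O(t+K\sqrt t+K^2)=O(t+K^2)$. ∎

It is folklore that the weighted mean of the positions locates a lone nonzero entry. When there are several positive entries, the mean splits the support instead. The next lemma uses both facts.

**Lemma 6.** *Let $y\ge0$ have $s$ nonzero entries, where $s$ is unknown. Suppose its coordinates are partitioned into known blocks of size at most $K$, each with positive sum. Then $y$ can be recovered with $O(s+K^3)$ sum queries.*

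*Proof.* Within each block, give the coordinates distinct labels $a_j\in\{1,\dots,K\}$. We maintain disjoint *active* sets, each with positive sum and each contained in a block. Initially these are the blocks.

In a round with $t$ active sets, use Lemma 5 and $t$ direct queries to compute, for every active set $I$,
$$c_I=\frac{\sum_{j\in I}a_jy_j}{y(I)}.$$
Then query $y(I^+)$, where $I^+=\{j\in I:a_j>c_I\}$. There are two cases.

* Suppose $y(I^+)=0$. Then every term of the zero sum $\sum_{j\in I}(c_I-a_j)y_j$ is nonnegative, so every term vanishes. The only nonzero entry in $I$ therefore has label $c_I$ and value $y(I)$. Record it and retire $I$.
* Suppose $y(I^+)>0$. Then $y(I\setminus I^+)>0$ too, since the smallest label in the support is at most the mean. Replace $I$ by $I^+$ and $I\setminus I^+$.

The round costs $O(t+K^2)$ queries. Every split strictly decreases set sizes, so there are at most $K$ rounds. The sets that are ever active form a binary forest with $s$ leaves, so there are at most $2s$ of them. The total cost is $O(s+K^3)$. ∎

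**Lemma 7.** *For integers $K,L\ge2$, a vector $x\in\mathbb R^L_{\ge0}$ with an unknown number $s$ of nonzero entries can be recovered with $O(\lceil\log_KL\rceil(s+K^3))$ sum queries.*

*Proof.* Place the coordinates at the leaves of a complete $K$-ary tree of depth $\lceil\log_KL\rceil$, padding with zeros. The value of a node is the sum of the leaves below it. Query the value of the root.

Suppose the values at one level are known. Apply Lemma 6 to the values of the children of the positive nodes, with siblings forming a block. This vector has at most $s$ nonzero entries, and a sum query to it is one sum query to $x$. All other nodes at the next level have value zero. So each level costs $O(s+K^3)$ queries. ∎

Taking $K=\lceil L^{1/21}\rceil$ gives the form that we use throughout. The case $L=1$ is trivial.

**Corollary 8 (Recover).** *A vector in $\mathbb R^L_{\ge0}$ with an unknown number $s$ of nonzero entries can be recovered with $O(s+L^{1/7})$ sum queries.*

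## 3. Connected components: proof of Theorem 1

Let $b=\lceil n^{1/7}\rceil$. On vectors of length at most $n$, Recover costs $O(s+b)$ queries. We use it in two ways.

**Lemma 9 (neighbors).** *For disjoint $X,Y\subseteq V$, the $s$ vertices of $Y$ that have a neighbor in $X$ can be found with $O(s+|Y|^{1/7})=O(s+b)$ cut queries.*

*Proof.* Recover the vector $(w(X,\{y\}))_{y\in Y}$. Its sum over $S\subseteq Y$ is $w(X,S)$. ∎

**Lemma 10 (independent subproblems).** *Let $U_1,\dots,U_h$ be disjoint nonempty sets of at most $b^2$ vertices each, with no edge between different sets. Spanning forests of all the graphs $G[U_i]$ can be found with $O(n)$ cut queries in total.*

*Proof.* Start with an empty forest $F_i$ on each $U_i$, and work in rounds. In a round, each $i$ proposes an untested pair $u_i,v_i\in U_i$ lying in different trees of $F_i$, if it has one. No edge joins different sets. So, for every set $S$ of proposing indices,
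$$\sum_{i\in S}w_{u_iv_i}=w\big(\{u_i:i\in S\},\{v_i:i\in S\}\big).\tag{1}$$
We can therefore run Recover on the vector $(w_{u_iv_i})_i$. Mark all proposed pairs as tested, and add those of positive weight to their forests.

After at most $b^4$ rounds there are no more proposals. Every pair in different trees of $F_i$ has then been found to have weight zero, so $F_i$ is a spanning forest.

Each nonzero entry found by Recover adds a forest edge, so there are at most $n$ such entries over all rounds. The total cost is $O(n+b^4\cdot b)=O(n)$. ∎

### Step 1: padded breadth-first search

Put $L_0=\emptyset$. For $t=1,2,\dots$, as long as $Y=V\setminus(L_1\cup\dots\cup L_{t-1})$ is nonempty, do the following.

1. Use Lemma 9 to find the set $N_t$ of vertices of $Y$ that have a neighbor in $L_{t-1}$.
2. If $|N_t|\ge b$, put $Z_t=\emptyset$. Otherwise let $Z_t$ consist of the first $\min(b,|Y|)-|N_t|$ vertices of $Y\setminus N_t$.
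3. Put $L_t=N_t\cup Z_t$.

This partitions $V$ into layers $L_1,\dots,L_T$. Every layer except possibly the last has at least $b$ vertices, so $T\le n/b+1$. The cost is $O(\sum_t|N_t|+Tb)=O(n)$.

The layers have two properties.

* **(A)** Every edge lies within a layer or joins consecutive layers. Indeed, every neighbor of $L_{t-1}$ that has not yet been placed goes into $L_t$.
* **(B)** If $Z_t\ne\emptyset$, then $|L_t|\le b$. In particular, $|Z_t|\le b$ always.

Let $G_t=G[L_1\cup\dots\cup L_t]$. Call a component of $G_t$ *live* if it meets $L_t$.

**Lemma 11.** *Every $G_t$ has at most $b$ live components.*

*Proof.* We use induction, starting from the empty graph $G_0$. If $Z_t\neq\emptyset$, the claim follows from (B).

Otherwise every vertex of $L_t$ has a neighbor in $L_{t-1}$. Each live component of $G_t$ then meets $L_{t-1}$, and so contains a live component of $G_{t-1}$. Components are disjoint, so $G_t$ has no more live components than $G_{t-1}$. ∎

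### Step 2: solve the thin windows together

For $1\le t\le T$, define the *window* $W_t=L_{t-1}\cup L_t$. Note that $\sum_t|W_t|\le2n$. Call $W_t$ *thin* if $|W_t|\le b^2$, and *thick* otherwise.

By (A), two windows whose indices differ by at least 3 are disjoint and have no edge between them. Apply Lemma 10 three times, once to the thin windows in each residue class of $t$ modulo 3. This gives a spanning forest of $G[W_t]$ for every thin window, with $O(n)$ queries in total.

### Step 3: sweep through the layers

For $t=1,\dots,T$, we compute the components of $G_t$ from those of $G_{t-1}$. By (A), every edge of $G_t$ that is not in $G_{t-1}$ lies inside $W_t$.

If $W_t$ is thin, we already know the components of $G[W_t]$. Together with the components of $G_{t-1}$ they determine those of $G_t$, and no query is needed.

Suppose $W_t$ is thick. The components of $G_{t-1}$ that are not live have no edge to $L_t$, so they remain components of $G_t$. Let $C_1,\dots,C_k$ be the live ones. By Lemma 11, $k\le b$.

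For $i=1,\dots,k$, use Lemma 9 to find the set $A_i$ of neighbors of $C_i$ in $N_t\setminus(A_1\cup\dots\cup A_{i-1})$. Every vertex of $N_t$ has a neighbor in $L_{t-1}$, so the sets $A_i$ partition $N_t$. These calls cost $O(|N_t|+b^2)$ queries.

Now consider the sets $C_i\cup A_i$ and the singletons $\{z\}$ for $z\in Z_t$. These are at most $2b$ disjoint connected sets, and they cover all of $G_t$ except the components set aside above. Test every pair of them for adjacency, using $O(b^2)$ queries. The answers determine the components of $G_t$.

A thick window thus costs $O(|N_t|+b^2)=O(|W_t|)$ queries, and the whole sweep costs $O(n)$. Since $G_T=G$, this proves the upper bound. The matching lower bound is the one from [HMT88] quoted in the introduction. ∎

## 4. Spanning forests: proof of Theorem 2

In a thick window, the algorithm above learns which component a vertex is adjacent to, but it does not learn an edge. The next lemma supplies the edges. Its first stage for simple graphs uses an observation of [LC24]: large neighborhoods are cheap to learn.

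**Lemma 12.** *Let $R$ and $C$ be disjoint vertex sets such that every vertex of $R$ has a neighbor in $C$. Put $M=|R|+|C|$. A neighbor in $C$ for every vertex of $R$ can be found with*

* *(a) $O(M)$ cut queries if $G$ is simple;*
* *(b) $O(M\log\log(M+4))$ cut queries in general.*

*Proof of (a).* Let $\beta=\lceil M^{1/7}\rceil$. Call a vertex of $R$ *unresolved* until we have found a neighbor for it.

*Stage 1: remove large neighborhoods.* For each $c\in C$ in turn, query its number $d$ of unresolved neighbors. If $d\ge\beta$, find and resolve them all by Lemma 9, at cost $O(d+\beta)=O(d)$. This stage costs $O(M)$. Let $R'$ be the set of vertices still unresolved. Every $c\in C$ has fewer than $\beta$ neighbors in $R'$.

*Stage 2: form small subproblems.* Partition $C$ into $g=\lceil|C|/\beta\rceil$ groups $C_1,\dots,C_g$ of size at most $\beta$. For $i=1,\dots,g$, find the set $R_i$ of neighbors of $C_i$ in $R'\setminus(R_1\cup\dots\cup R_{i-1})$. This costs $O(|R'|+g\beta)=O(M)$. The sets $R_i$ partition $R'$, and
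$$|R_i|\le w(C_i,R')<\beta^2,\qquad w(C_i,R_j)=0\quad\text{for }i<j.\tag{2}$$

*Stage 3: make the subproblems independent.* We color the indices $j=1,\dots,g$ in order, using $\beta^2$ colors. When $j$ is to be colored, define for each color $\gamma$
$$z_\gamma=w\Big(C_j,\ \bigcup\{R_i: i<j,\ i\text{ has color }\gamma\}\Big).$$
These are nonnegative integers, and by (2) their sum is less than $\beta^2$. Any subset sum of them costs three cut queries.

Maintain a set $\Gamma$ of colors with $\sum_{\gamma\in\Gamma}z_\gamma<|\Gamma|$, starting from all colors. When $\Gamma$ is split into two nearly equal parts, at least one part satisfies the same inequality, and we keep that part. After $O(\log(2\beta))$ queries we reach a single color $\gamma$ with $z_\gamma<1$, so $z_\gamma=0$. Give $j$ this color.

This stage costs $O(g\log(2\beta))=O(M)$. Together with (2), it ensures that $w(C_i,R_j)=0$ for all distinct $i,j$ of the same color.

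*Stage 4: solve each color class.* Fix a color and work in rounds. Each index $i$ of that color proposes an untested pair $(r_i,c_i)\in R_i\times C_i$ with $r_i$ unresolved, if it has one. By Stage 3, identity (1) holds for these pairs, so Recover finds their weights. Each nonzero entry resolves a new vertex.

Since $|R_i\times C_i|<\beta^3$, the proposals end within $\beta^3$ rounds. All of $R_i$ is then resolved, because each of its vertices has a neighbor in $C_i$. Over all colors, the cost is $O(|R'|+\beta^2\cdot\beta^3\cdot\beta)=O(M)$.

*Proof of (b).* If $R=\emptyset$, stop. If $|C|\le4$, test all pairs. Otherwise split $C$ into at most $\lceil\sqrt{|C|}\,\rceil$ groups $C_i$, each of size at most $\lceil\sqrt{|C|}\,\rceil$. As in Stage 2, find for each $i$ the set $R_i$ of vertices of $R$ whose first adjacent group is $C_i$. By Lemma 9 this costs
$$O\big(|R|+\sqrt{|C|}\cdot|R|^{1/7}\big)=O(|R|+|C|).$$
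Recurse on the pairs $(R_i,C_i)$. The subproblems at any one depth are disjoint, so each depth costs $O(M)$. The recursion has depth $O(\log\log(M+4))$. ∎

*Proof of Theorem 2.* Run Steps 1 and 2 of Section 3. During the sweep, maintain a spanning forest of $G_t$. For a thin window, go through the edges of its known spanning forest and add each one that does not close a cycle.

For a thick window, apply Lemma 12 with $R=N_t$ and $C=L_{t-1}$, and attach each vertex of $N_t$ as a leaf. By Lemma 11 and (B), at most $2b$ trees now meet $W_t$, counting the isolated vertices of $Z_t$. All other trees already span components of $G_t$.

Test all pairs of these trees for adjacency, and choose a spanning forest of the resulting graph on at most $2b$ nodes. For each chosen pair of trees $X,Y$, find an edge between them with $O(\log n)$ queries, by repeatedly halving $X$ and then $Y$ while keeping $w(X,Y)>0$. Adding these edges gives a spanning forest of $G_t$.

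Apart from Lemma 12, a thick window costs $O(b^2+b\log n)=O(b^2)=O(|W_t|)$ queries. Both bounds now follow from $\sum_t|W_t|\le2n$. ∎

**Corollary 13.** *Whether a simple graph is $k$-edge-connected can be decided deterministically with $O(kn)$ cut queries.*

*Proof.* Following Nagamochi and Ibaraki [NI92], find a spanning forest and delete its edges, $k$ times. Deletions are simulated by subtracting the known edges from each answer. For every cut, either all its edges lie in the union of the forests, or each of the $k$ forests crosses it. So the union is $k$-edge-connected exactly when $G$ is. ∎

## 5. Hypergraphs: proof of Theorem 3

For a hypergraph, $\operatorname{cut}(S)$ is the total weight of the hyperedges that meet both $S$ and its complement. Chakrabarty and Liao [CL26] reduce hypergraph connectivity to coin weighing and weighted graph connectivity, extending the merging scheme of [CL24]. They use randomized algorithms for both subroutines. We give a short version of their reduction and substitute our deterministic ones.

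Let $H$ be the graph that joins two vertices when they share a hyperedge of positive weight. Its components are those of the hypergraph. For disjoint $X,Y$, put
$$J(X,Y)=\operatorname{cut}(X)+\operatorname{cut}(Y)-\operatorname{cut}(X\cup Y).$$
A hyperedge $e$ that misses $X$ or $Y$ contributes zero to $J(X,Y)$. One that meets both contributes $2w_e$ if $e\subseteq X\cup Y$, and $w_e$ otherwise.

We find the components of $H[U]$ recursively, starting with $U=V$. If $|U|>1$, split $U$ into nearly equal halves $U_1,U_2$. Let $\mathcal A$ and $\mathcal B$ be the families of components of $H[U_1]$ and $H[U_2]$.

A hyperedge of positive weight meets at most one member of $\mathcal A$ and at most one member of $\mathcal B$. Hence, for all $\mathcal A'\subseteq\mathcal A$ and $\mathcal B'\subseteq\mathcal B$,
$$J\Big(\bigcup\mathcal A',\bigcup\mathcal B'\Big)=\sum_{A\in\mathcal A'}\sum_{B\in\mathcal B'}J(A,B).\tag{3}$$

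Let $D$ be the bipartite graph on $\mathcal A\cup\mathcal B$ with weights $J(A,B)$. Its components give the components of $H[U]$. The cut value of $\mathcal A'\cup\mathcal B'$ in $D$ is the sum of (3) for the pairs $(\mathcal A',\mathcal B\setminus\mathcal B')$ and $(\mathcal A\setminus\mathcal A',\mathcal B')$. So a cut query to $D$ costs six hypergraph queries.

Run Recover on $(J(A,U_2))_{A\in\mathcal A}$ and on $(J(U_1,B))_{B\in\mathcal B}$, using (3) for the sum queries. This identifies the $d$ non-isolated vertices of $D$ with $O(d+|U|^{1/7})$ queries. Then apply Theorem 1 to these $d$ vertices, at cost $O(d)$.

This merge reduces the number of components by at least $d/2$. The values $d$ therefore sum to at most $2n$ over the whole recursion. The remaining terms sum to
$$O\Big(\sum_{i=0}^{\lceil\log_2n\rceil}2^i(n/2^i)^{1/7}\Big)=O(n).\qquad∎$$

## 6. Optimal reconstruction: proof of Theorem 4

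**Vectors.** For $g=2,4,8,\dots$, run the algorithm of Lemma 7 with $K=\lceil g^{1/3}\rceil$. Abort a run if it exceeds the query bound that the lemma guarantees for $s\le g$. Any run that finishes is correct, and some run with $g<2m\le2n$ finishes.

The run with parameter $g$ costs $O(g\log n/\log g)$. Summing over the powers of two below $2m$ gives $O(m\log n/\log m)$.

**Graphs.** Let $A$ be the weighted adjacency matrix, which has $2m$ nonzero entries. For arbitrary $X,Y\subseteq V$,
$$\sum_{u\in X}\sum_{v\in Y}A_{uv}=\operatorname{add}(X\cup Y)+\operatorname{add}(X\cap Y)-\operatorname{add}(X\setminus Y)-\operatorname{add}(Y\setminus X).$$
So the sum of any submatrix costs four queries.

First recover the vector of row sums. It has at most $2m$ nonzero entries, so this costs $O(m\log n/\log m)$ queries. Delete the isolated vertices, leaving $M\le2m$ vertices, and put $\beta=\lceil M^{1/7}\rceil$. Since $m\le n^2$, it suffices to finish with $O(m)$ queries.

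1. Partition the rows into $\lceil M/\beta\rceil$ groups of size at most $\beta$, and do the same for the columns. This divides $A$ into blocks. For each row group, Recover its vector of block sums. We learn which blocks are nonzero at total cost $O(m+\lceil M/\beta\rceil\beta)=O(m)$.

2. Call a row group or column group *heavy* if it contains at least $\beta^2$ nonzero blocks. Recover each row or column of a heavy group separately. A heavy group with $s$ nonzero entries has $s\ge\beta^2$, so it costs $O(s+\beta^2)=O(s)$. The total is $O(m)$.

3. Form a bipartite graph whose vertices are the remaining groups and whose edges are the nonzero blocks between them. Its maximum degree is less than $\beta^2$. Say that two edges conflict if they share an endpoint or are joined by an edge. Each edge conflicts with fewer than $2\beta^4$ others. Greedy coloring therefore partitions the edges into at most $2\beta^4$ induced matchings, with no queries.

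4. Fix one of these matchings and one of the $\beta^2$ positions within a block. Consider the vector of entries at that position in the blocks of the matching, omitting blocks too small to have that position. A subset sum of this vector equals the sum of the submatrix on the corresponding rows and columns, because all other entries of that submatrix lie in zero blocks. Run Recover on this vector, and do so for every matching and position.

Step 4 makes at most $2\beta^6$ calls, and each remaining nonzero entry occurs in exactly one of them. It therefore costs $O(m+\beta^7)=O(m)$, and afterwards all of $A$ is known. ∎

## 7. A remaining question

The bounds of Theorems 1–4 are optimal up to constant factors, with one possible exception. For arbitrary real weights we find the components with $O(n)$ queries, but our bound for finding the edges of a spanning forest is $O(n\log\log n)$. The loss occurs only in Lemma 12(b). We do not know whether it is necessary.
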